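# Existence of Skyrmions of baryon number two and of infinitely many higher baryon numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Skyrme energy on $\mathbb R^3$ attains its infimum in degree two and in infinitely many further degrees, with or without a pion mass. Existence was previously known only in degrees $\pm1$. No symmetry or regularity is assumed. For positive pion mass we also show that every degree is either attained or splits into exactly two attained degrees.

## 1. Introduction

Identify $S^3$ with the unit quaternions and fix a pion mass $m\ge0$. For $u\in H^1_{\rm loc}(\mathbb R^3;S^3)$ put
$$|\Lambda u|^2=\sum_{i<j}|\partial_iu\wedge\partial_ju|^2,\qquad \rho_u=|\nabla u|^2+|\Lambda u|^2+m^2|u-1|^2,\qquad E(u)=\int_{\mathbb R^3}\rho_u .$$
Skyrme's original model is the case $m=0$. Let $X$ be the set of maps with $E(u)<\infty$ and $u-1\in L^6$. By Sobolev's inequality, the last condition only normalises the value at infinity. The degree, or baryon number, is
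$$\deg u=\frac1{2\pi^2}\int b(u),\qquad b(u)=\det(u,\partial_1u,\partial_2u,\partial_3u).$$
Esteban and Müller [4] proved that $\deg u\in\mathbb Z$ for every $u\in X$. Set
$$I_B=\inf\{E(u):u\in X,\ \deg u=B\},\qquad \mathcal A=\{B\ne0: I_B\text{ is attained}\}.$$
Conjugation $u\mapsto\bar u$ shows that $I_{-B}=I_B$ and $\mathcal A=-\mathcal A$. The minimisers, called Skyrmions, model atomic nuclei, and $B=2$ corresponds to the deuteron. They have been computed numerically for many degrees [11].

### Previous results

The following results concern $m=0$.

* Esteban [2, 3] and Lin and Yang [9] proved that $\pm1\in\mathcal A$. They also proved that $B\in\mathcal A$ if all strict binding inequalities for $I_B$ hold.
* Manton, Schroers and Singer [10] proved that two distant solutions attract in a suitable orientation if the orders of their leading multipoles differ by at most two. They assume weighted $C^{1,\alpha}$ bounds, which are not known for minimisers.
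* Schroers [13] deduced existence in higher degrees, assuming those bounds and that every leading multipole has order at most three.

To my knowledge, no degree with $|B|\ge2$ was known to be attained, for any $m$.

### New results

**Theorem 1.** *Let $m\ge0$.*

1. *The infima $I_{\pm1}$ and $I_{\pm2}$ are attained.*
2. *For every integer $N\ge1$ there is $B\in\mathcal A$ with $N<B<3N$.*
3. *Every $B\neq0$ is a finite sum of degrees $B_j\in\mathcal A$ with pairwise distinct absolute values and $I_B=\sum I_{B_j}$.*

Call $u$ *compactly supported* if $u=1$ outside a bounded set.

**Theorem 2.** *Let $m>0$ and $B\ne0$. Either $B\in\mathcal A$, or $B=k+l$ and $I_B=I_k+I_l$, where $k,l\in\mathcal A$ and $I_k$ has a compactly supported minimiser. Moreover $\#(\mathcal A\cap[1,\frac32N))\ge\sqrt N$ for every integer $N\ge1$.*

Both follow from a binding theorem.

**Theorem 3.** *Let $u,v$ be minimisers of degrees $k,l\neq0$, neither of them compactly supported.*

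*(a) For every $m\ge0$, $I_{2k}<2I_k$.*

*(b) For every $m>0$, $I_{k+l}<I_k+I_l$.*

We do not prove existence in all degrees. For $m>0$, Theorem 2 reduces that question to excluding compactly supported minimisers.

### Method

We use the doubling argument that Frank, Gontier and Lewin [1], following [5], applied to Lieb–Thirring constants. They place two copies of an optimiser far apart and show that the gain from the region between them beats the overlap errors. The resulting inequality between $N$ and $2N$ gives optimisers of rank two and of infinitely many other ranks.

Here the second copy is a mirror image with one pion component reversed, which is the attractive channel of the physics literature [11]. The gain is proportional to the energy beyond the mirror, so no asymptotic expansion is needed. Lemma 7 replaces the missing regularity theory.

Constants $C$ may depend on $m$. We write $x=(x_1,x')$ and $E(u;\Omega)=\int_\Omega\rho_u$.

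## 2. Products, bounds and decomposition

Let $\lambda_1,\lambda_2,\lambda_3$ be the singular values of $\nabla u$. Then $|b(u)|=\lambda_1\lambda_2\lambda_3$, so
$$3|b(u)|\le|\nabla u||\Lambda u|\le\tfrac12\rho_u,\qquad 3|b(u)|^{4/3}\le|\Lambda u|^2. \tag{1}$$
In particular, if $u,v\in X$ agree outside $\Omega$ and $E(u;\Omega)+E(v;\Omega)<12\pi^2$, they have the same degree. We also use that, for components $u^\alpha,u^\beta$ of $u$, the field $\nabla u^\alpha\times\nabla u^\beta$ lies in $L^2$ and is divergence free.

For $Y=(Y_1,Y_2,Y_3)$ with $Y_i\in\operatorname{Im}\mathbb H=\mathbb R^3$, put
$$F(Y)=|Y|^2+\sum_{i<j}|Y_i\times Y_j|^2,\qquad J=\tfrac12\nabla F .$$
Given $u,v\in X$, let $L_i=\bar u\,\partial_iu$ and $R_i=(\partial_iv)\bar v$. Since $\partial_i(uv)=u(L_i+R_i)v$,
$$\rho_{uv}=F(L+R)+m^2|u-\bar v|^2,\qquad b(uv)=\det(L+R). \tag{2}$$
Note also that $|J(L)-L|\le C|\nabla u||\Lambda u|\le C\rho_u$.

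**Lemma 4.** *If $|L||R|\in L^2$, then $uv\in X$ and $\deg uv=\deg u+\deg v$. Moreover $I_{k+l}\le I_k+I_l$ for all $k,l$.*

*Proof.* The energy is finite by (2). We have
$$\partial_iL_j-\partial_jL_i=-2L_i\times L_j,\qquad \partial_iR_j-\partial_jR_i=2R_i\times R_j.$$
Hence
$$\det(L+R)-\det L-\det R=\tfrac12(L\cdot\operatorname{curl}R-R\cdot\operatorname{curl}L).$$
This integrates to zero because $L$, $R$ and their curls lie in $L^2$.

Now replace $v$ by $v_a=v(\cdot-a)$. The function $a\mapsto\int|L|^2|R(\cdot-a)|^2$ is integrable, so it tends to zero along some sequence $|a_n|\to\infty$. The other cross terms in (2) either are controlled by it or pair a fixed $L^2$ function with a translate of another. Thus $E(uv_{a_n})\to E(u)+E(v)$. ∎

For $\zeta\in\mathbb R^3$ with $|\zeta|\le\frac12$, let $q(\zeta)=\sqrt{1-|\zeta|^2}+\zeta\in S^3$. If $v=q(\zeta(x))$, then $R=\nabla\zeta+O(|\zeta||\nabla\zeta|)$. Also
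$$F(L+R)=F(L)+2J(L)\cdot R+|R|^2+O(|L|^2|R|^2+|R|^4).$$
So for $|\nabla\zeta|\le1$, formula (2) gives
$$\begin{aligned}\rho_{u\,q(\zeta)}={}&\rho_u+2J(L)\cdot\nabla\zeta+2m^2\operatorname{Im}u\cdot\zeta+\big(1+O(|\zeta|+|\nabla\zeta|)\big)\big(|\nabla\zeta|^2+m^2|\zeta|^2\big)\\&+O\big(\rho_u(|\zeta|^2+|\nabla\zeta|^2)+\rho_u^{1/2}|\zeta||\nabla\zeta|\big).\end{aligned}\tag{3}$$

**Lemma 5.** *There is $c=c(m)>0$ with $c|B|\le I_B<2c|B|$ for all $B\ne0$.*

*Proof.* The lower bound is a crude form of Harland's [7]. Let $\deg u=B$, and let $E_2,E_4,E_0$ be the integrals of $|\nabla u|^2,|\Lambda u|^2,|u-1|^2$. By (1), $E_2E_4\ge36\pi^4B^2$.

If $m>0$, then $(\operatorname{Re}u)\,b(u)=\det\nabla\operatorname{Im}u$ has integral zero. Since $(1-\operatorname{Re}u)^4\le4|u-1|^2$, Hölder's inequality and (1) give
$$2\pi^2|B|\le\int(1-\operatorname{Re}u)|b(u)|\le(4E_0)^{1/4}(E_4/3)^{3/4}.$$
That is, $E_0E_4^3\ge108\pi^8B^4$. For every $m\geq 0$, taking $y=E_4/|B|$ therefore gives $E(u)\ge c|B|$, where
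$$c=\min_{y>0}\big(y+36\pi^4y^{-1}+108\pi^8m^2y^{-3}\big).$$
Let $y_*$ attain this minimum.

The map $\cos f+\frac x{|x|}\sin f$ with $f=\pi(1-|x|)_+$ has degree $\pm1$. Using $\int_0^\infty t^{-2}\sin^4t\,dt=\pi/4$, we find
$$E_2=4\pi\big(\tfrac{\pi^2}3+1\big),\qquad E_4\le5\pi^3,\qquad E_0=8\pi\big(\tfrac13-\tfrac2{\pi^2}\big).$$
Thus $E_2E_4<86\pi^4<4\cdot36\pi^4$ and $E_0E_4^3<1290\pi^8<16\cdot108\pi^8$. Both products are dilation invariant. Dilating so that $E_4=2y_*$ gives $I_1<2c$, and Lemma 4 completes the proof. ∎

For $m=0$ the next statement is essentially in [3, 9].

**Lemma 6.** *Every $B\ne0$ has an optimal decomposition: a finite sum $B=\sum B_j$ with $B_j\in\mathcal A$ and $I_B=\sum I_{B_j}$. In any such decomposition, $|B_j|<\frac32|B|$.*

*Proof.* Take a smooth partition of unity $\chi_z=\chi(\cdot-z)$, $z\in\mathbb Z^3$, subordinate to the cubes $Q_z=z+(-1,1)^3$. Let $u_z$ be the mean of $u$ on $Q_z$. Write $b(u)=\det(u-u_z,\nabla u)+\det(u_z,\nabla u)$ and integrate the second term by parts. By (1), the bound $|\Lambda u|^{4/3}\le\rho_u$ and the Sobolev–Poincaré inequality,
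$$\Big|\int\chi_zb(u)\Big|\le C\|u-u_z\|_{L^4(Q_z)}\big\||b(u)|+|\Lambda u|\big\|_{L^{4/3}(Q_z)}\le CE(u;Q_z)^{5/4}. \tag{4}$$

Let $u_n$ be a minimising sequence for $I_B$. For each $n$, select $K$ lattice points with the largest values of $E(u_n;Q_z)$. All other values are $O(1/K)$, and their sum is bounded. Hence the sum of (4) over the unselected points is $O(K^{-1/4})$. Fix $K$ so that this sum is at most $\pi^2$.

Along a subsequence, the selected points stay within bounded distance of lattice points $y_n^1,\dots,y_n^p$ whose mutual distances diverge. We may assume $u_n(\cdot+y_n^j)\rightharpoonup u^j$ in $H^1_{\rm loc}$. The $2\times2$ minors converge in distributions, hence weakly in $L^2$. By integration by parts and (1), the $3\times3$ minors then converge weakly in $L^{4/3}$, and so does $b$. Therefore
$$\sum E(u^j)\le I_B,\qquad \Big|B-\sum\deg u^j\Big|\le\tfrac12.$$
If $m=0$, we multiply each $u^j$ by a constant so that it lies in $X$.

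The integers $B_j=\deg u^j$ thus add up to $B$. Lemma 4 gives $I_B\le\sum I_{B_j}\le\sum E(u^j)\le I_B$, so every $u^j$ is a minimiser. Discard those of degree zero.

Finally, Lemma 5 gives $\sum_i|B_i|<2|B|$. Hence $2|B_j|\le|B|+\sum_i|B_i|<3|B|$. ∎

## 3. Making a slice uniformly small

For $u\in X$ put
$$\varepsilon(s)=E(u;\{x_1>s\}),\qquad\mu(s)=\int_{\mathbb R^2}\rho_u(s,x')\,dx'.$$
For almost every $s$, the trace $u(s,\cdot)$ lies in $H^1_{\rm loc}$, its derivatives are the restrictions of those of $u$, and $\mu(s)=-\varepsilon'(s)$. Call such $s$ *good*.

A slice of small energy need not be uniformly close to $1$, and the quartic term obstructs the usual cutoff constructions. We approximate the slice by a map that factors through a tree, as in the classical width estimate for surfaces [6, Appendix 1]. Contracting along the tree costs no quartic energy.

**Lemma 7.** *There is $\delta_0>0$ with the following property. Let $s$ be good, $\mu=\mu(s)$, $g=u(s,\cdot)$, $0<\delta\le\delta_0$ and $\mu+\varepsilon(s)\le\delta^3$. Then there is $H\in H^1_{\rm loc}([0,\delta]\times\mathbb R^2;S^3)$ of energy at most $C\delta\mu$ with $H(0,\cdot)=g$ and $H(\delta,\cdot)=q(f)$, where*
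$$\|f\|_\infty\le C\delta,\qquad\|f-\operatorname{Im}g\|_2^2\le C\delta^2\mu,\qquad\int|\nabla f|^2+|\partial_2f\wedge\partial_3f|^2+m^2|f|^2\le C\mu. \tag{5}$$

*Proof.* By Sobolev's inequality on the half-space,
$$\|g-1\|_4^4\le4\int_{x_1>s}|u-1|^3|\nabla u|\le C\varepsilon(s)^2\le C\delta^6.$$
If $\mu=0$, then $g=1$ and there is nothing to prove. Assume $\mu>0$.

*Step 1: smoothing and a grid.* By Poincaré's inequality in two dimensions, the mollifications of $g$ are uniformly close to $S^3$ (see [12]). Projecting them gives smooth $g_n:\mathbb R^2\to S^3$ with $g_n-g\to0$ in $H^1$. Define a Riemannian metric $G_n$ on $\mathbb R^2$ by
$$|\xi|_n^2=|\partial_\xi g_n|^2+n^{-1}e^{-|x'|^2}|\xi|^2 .$$
For large $n$ we have $\int\operatorname{tr}G_n\le2\mu$, so the total $G_n$-area is at most $\mu\le\delta^2$. The map $g_n$ is 1-Lipschitz from $G_n$ to the geodesic distance on $S^3$.

We have $\int\big|\nabla|g_n-1|^3\big|\le C\delta^{9/2}$. So each strip $j\delta<x_i<(j+1)\delta$, with $i=2,3$ and $j\in\mathbb Z$, contains a line on which $|g_n-1|^3\le C\delta^{7/2}$. These lines cut the plane into closed rectangles $Q$ with sides at most $2\delta$. For small $\delta_0$, we have $\operatorname{dist}(g_n,1)\le\delta$ on $\partial Q$.

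In Steps 2–4 we fix $n$ and $Q$, and write $x$ for points of $Q$.

*Step 2: level sets.* Let $d(x)$ be the $G_n$-distance from $x$ to $\partial Q$. Then $|\partial_\xi d|\le|\xi|_n$, and Poincaré's inequality gives
$$\int_Qd^2\le4\delta^2\int_Q\operatorname{tr}G_n. \tag{6}$$
Put $t_0=0$. For $k\ge1$, use the coarea formula to choose $t_k\in[2k\delta,(2k+1)\delta]$ with $\mathcal H^1_{G_n}(\{d=t_k\})\le\delta$. Then $\delta\le t_{k+1}-t_k\le3\delta$.

Let $\Omega$ be a component of $\{d>t_k\}$ with $k\ge1$. In the sphere $\mathbb R^2\cup\{\infty\}$, the complement of $\{d>t_k\}$ is connected, because shortest paths join $\{d\le t_k\}$ to $\partial Q$ within that set. So the complement of $\Omega$ is connected. A domain in the sphere with connected complement has connected boundary. Thus $\partial\Omega$ is a connected subset of $\{d=t_k\}$, and its $G_n$-diameter is at most $\delta$.

Choose $p_\Omega\in g_n(\partial\Omega)$. For $k=0$ the only component is $\Omega=\operatorname{int}Q$, and we set $p_\Omega=1$. A shortest path from $x\in\Omega$ to $\partial Q$ meets $\partial\Omega$ after length $d(x)-t_k$. Hence
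$$\operatorname{dist}(g_n(x),p_\Omega)\le4\delta\qquad\text{if }x\in\Omega,\ d(x)\le t_{k+1}. \tag{7}$$
If $\Omega'\subset\Omega$ is a component of $\{d>t_{k+1}\}$, then $\partial\Omega'\subset\Omega$, so $\operatorname{dist}(p_\Omega,p_{\Omega'})\le4\delta$.

*Step 3: contraction along the tree.* When $t_k<d(x)$, let $\Omega_k(x)$ be the component of $\{d>t_k\}$ containing $x$. Define a path $\gamma_x:[0,d(x)]\to S^3$ as follows. It equals $1$ on $[0,t_1]$. On $[t_k,t_{k+1}]$ with $k\ge1$, it follows the constant-speed shortest geodesic from $p_{\Omega_{k-1}(x)}$ to $p_{\Omega_k(x)}$. It is stopped at time $d(x)$. Its speed is at most $4$. Put
$$T(\theta,x)=\gamma_x(\theta d(x)),\qquad0\le\theta\le1 .$$
Then $T=1$ if $\theta=0$ or $d(x)\le2\delta$. By (7), $|T(1,x)-g_n(x)|\le8\delta$.

If $\tau<d(x_0)$, then $\gamma_x=\gamma_{x_0}$ on $[0,\tau]$ for all $x$ near $x_0$. So near any point $(\theta_0,x_0)$ with $\theta_0<1$, either $T$ is constant or $T(\theta,x)=\gamma_{x_0}(\theta d(x))$. Consequently, almost everywhere,
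$$|\partial_\theta T|\le4d,\qquad|\partial_\xi T|\le4|\xi|_n,\qquad\operatorname{rank}DT\le1 .$$
Since $T$ is continuous in $\theta$, it is Lipschitz on $[0,1]\times Q$.

*Step 4: the homotopy.* Let $\Pi(y)=y/|y|$. For $0\le\theta\le1$ put
$$H_n(\theta,\cdot)=\Pi\big(g_n+\theta\min(d/\delta,1)\,(T(1,\cdot)-g_n)\big).$$
For $1\le\theta\le2$ put $H_n(\theta,\cdot)=H_n(1,\cdot)$ on $\{d\le\delta\}$, and $H_n(\theta,\cdot)=T(2-\theta,\cdot)$ on $\{d\ge\delta\}$. Both expressions equal $1$ on $\{d=\delta\}$.

In the first stage $|\partial_\theta H_n|\le C\min(d,\delta)$. In the second stage $\partial_\theta H_n\wedge\partial_\xi H_n=0$. Therefore
$$|\partial_\xi H_n|\le C|\xi|_n,\quad|\partial_\theta H_n|\le Cd,\quad|\partial_\theta H_n\wedge\partial_\xi H_n|\le C\delta|\xi|_n,\quad|H_n(2,\cdot)-1|\le C\delta. \tag{8}$$
Also $H_n=g_n$ on $\partial Q$, so the maps on the different rectangles fit together.

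*Step 5: the limit.* By (6) and (8), a subsequence converges weakly in $H^1_{\rm loc}([0,2]\times\mathbb R^2)$ to an $S^3$-valued map $H$, with $H(0,\cdot)=g$ and $|H(2,\cdot)-1|\le C\delta$. The $2\times2$ minors converge in distributions, so
$$\iint|\partial_\theta H|^2+\sum_{i=2,3}|\partial_\theta H\wedge\partial_iH|^2\le C\delta^2\mu .$$
In particular $\|H(\theta,\cdot)-g\|_2^2\le C\delta^2\mu$, which controls the mass term.

For fixed $\xi$, we have $|\xi|_n\to|\partial_\xi g|$ strongly in $L^2$. So for each $\theta$, at almost every point, $|\partial_\xi H(\theta,\cdot)|\le C|\partial_\xi g|$ for all $\xi$. Taking determinants of the corresponding quadratic forms gives
$$|\partial_2H\wedge\partial_3H|\le C|\partial_2g\wedge\partial_3g| .$$
Put $f=\operatorname{Im}H(2,\cdot)$ and rescale $[0,2]$ to $[0,\delta]$. The energy bound and (5) follow. ∎

## 4. Two copies bind: proof of Theorem 3(a)

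Since $u$ is not compactly supported, after a rotation we have $\varepsilon(s)>0$ for all $s$.

**Step 1: choice of a plane.** The function $\psi=\varepsilon^{1/4}$ is bounded, monotone and locally absolutely continuous, so $\psi'\in L^1(\mathbb R)$. The set where the Hardy–Littlewood maximal function of $\psi'$ exceeds a given $\eta>0$ has finite measure. Hence there are sequences $\eta\to0$ and $s\to\infty$, with $s$ good, such that
$$\varepsilon(s-r)\le(\delta+\eta r)^4\quad\text{for all }r>0,\qquad\text{where }\delta=\psi(s). \tag{9}$$
All limits in this section are along these sequences. Write $\varepsilon=\varepsilon(s)=\delta^4$ and $\mu=\mu(s)$. By (9), $\mu\le4\eta\delta^3$. So Lemma 7 applies, and $\delta\mu=o(\varepsilon)$.

**Step 2: replacing the tail by a linear one.** Take $H$ and $f$ from Lemma 7. Write $\mathcal D(h)=\int|\nabla h|^2+m^2|h|^2$. Let $A=(-\Delta_{x'}+m^2)^{1/2}$ and $h(y,\cdot)=e^{-yA}f$ for $y>0$. This $h$ minimises $\mathcal D$ among the $L^6$ extensions of $f$ to the half-space.

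Another extension is obtained by running $\operatorname{Im}H$ backwards and then following $\operatorname{Im}u$ on $\{x_1>s\}$. Hence
$$\|A^{1/2}f\|_2^2=\mathcal D(h)\le\varepsilon+C\delta\mu=\varepsilon+o(\varepsilon). \tag{10}$$
Cauchy–Schwarz in Fourier space, with radial variable $a=(|\xi|^2+m^2)^{1/2}$, gives for $j=0,1$
$$|\nabla^jh(y,x')|^2\le C\|A^{1/2}f\|_2^2\int_m^\infty a^{2j}e^{-2ya}\,da\le C\varepsilon\,y^{-1-2j}. \tag{11}$$

For $0\le y\le\delta$ let $f_y=(1-y/\delta)f+(y/\delta)h(\delta,\cdot)$. By (5) and (11), both $\partial_yf_y$ and $\nabla_{x'}h(\delta,\cdot)$ are bounded by $C$ pointwise. In $L^2(\mathbb R^2)$ they are bounded by $\|Af\|_2\le C\sqrt\mu$. Expanding the minors and using (5), we see that $q(f_y)$ has energy at most $C\delta\mu$ on $[0,\delta]\times\mathbb R^2$.

Put $t=s+2\delta$. On all of $\mathbb R^3$ define
$$r(x)=\delta+|x_1-t|,\qquad z(x)=h(r(x),x').$$
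By (11), $z$ and $\nabla z$ tend to zero uniformly. Define
$$\tilde u=\begin{cases}u,&x_1\le s,\\ H(x_1-s,x'),&s\le x_1\le s+\delta,\\ q(f_{x_1-s-\delta}),&s+\delta\le x_1\le t,\\ q(z),&x_1\ge t.\end{cases}$$
Then $\tilde u\in X$. With $D=\mathcal D(z;\{x_1>t\})$,
$$E(\tilde u)=I_k-\varepsilon+D+o(\varepsilon).$$
By (1), $\deg\tilde u=k$, so $E(\tilde u)\ge I_k$. Together with (10), this gives
$$D=\varepsilon+o(\varepsilon),\qquad E(\tilde u)=I_k+o(\varepsilon). \tag{12}$$

**Step 3: the overlap is negligible.** We claim that
$$\int\rho_{\tilde u}\,(|z|^2+|\nabla z|^2)=o(\varepsilon). \tag{13}$$
By (11), it suffices to show $\int\rho_{\tilde u}(r^{-1}+r^{-3})\to0$. There are three regions.

* The half-space $x_1>s-\delta$ carries energy $O(\delta^4)$, so it contributes $O(\delta)$.
* For $\ell=2^j\delta\le1$ with $j\geq 0$, the slab $\ell\le s-x_1\le2\ell$ contributes at most $2\ell^{-3}(\delta+2\eta\ell)^4$, by (9). The sum over $j$ is $O(\delta+\eta^4)$.
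* The region $x_1<s-1$ contributes at most $2\int_{x_1<s-1}\rho_u/(s-x_1)$. This tends to zero by dominated convergence.

**Step 4: adding the mirror field.** Choose $\alpha\in\{1,2,3\}$ for which the component $z^\alpha$ has the smallest value of $\mathcal D$. Let $\Sigma$ be the reflection of $\mathbb H$ that reverses the $\alpha$-th imaginary component. For $|\theta|\le1$ put
$$w_\theta=\tilde u\,q(\theta\Sigma z).$$
The second factor has small energy, hence degree zero. By Lemma 4, $w_\theta\in X$ has degree $k$.

Since $z$ is even about the plane $x_1=t$, we have $\mathcal D(\Sigma z)=2D$. So (3), (12), (13) and Cauchy–Schwarz give
$$E(w_\theta)=I_k+\theta\beta+2\theta^2\varepsilon+o(\varepsilon),$$
where $\beta$ does not depend on $\theta$. Now $E(w_\theta)\ge I_k$ for each fixed $\theta$ of either sign. Hence $\limsup|\beta|/\varepsilon\le2|\theta|$ for every $\theta\ne0$, and so $\beta=o(\varepsilon)$. Thus
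$$E(w_1)=I_k+2\varepsilon+o(\varepsilon).$$

On $x_1\ge t$ we have $w_1=q(z)q(\Sigma z)$, so
$$\operatorname{Im}w_1=\sqrt{1-|z|^2}\,(z+\Sigma z)+z\times\Sigma z .$$
The $\alpha$-th component of this vector vanishes identically. By the choice of $\alpha$,
$$E(w_1;\{x_1>t\})\ge\mathcal D(z+\Sigma z;\{x_1>t\})-o(\varepsilon)\ge\tfrac83\varepsilon-o(\varepsilon).$$
Therefore
$$E(w_1;\{x_1<t\})\le I_k-\tfrac23\varepsilon+o(\varepsilon).$$

**Step 5: doubling.** Let $U=w_1$ on $x_1<t$, and $U(x)=\Sigma w_1(2t-x_1,x')$ on $x_1>t$. The traces agree, so $U\in X$.

The reflections in the domain and in the target both reverse orientation. So the two halves contribute equally to the degree, and by (1) each contributes $k+O(\varepsilon)$. Hence $\deg U=2k$. Far enough along the sequence,
$$I_{2k}\le E(U)\le2I_k-\tfrac43\varepsilon+o(\varepsilon)<2I_k .\qquad∎$$

## 5. Positive mass: proof of Theorem 3(b)

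Let $m>0$ and let $u$ be a minimiser of nonzero degree. Put $\phi=\operatorname{Im}u$ and $S=J(L)-\nabla\phi$. Since $L-\nabla\phi=\operatorname{Im}((\bar u-1)\nabla u)$,
$$|L-\nabla\phi|+|S|\le C\rho_u. \tag{14}$$
By (3), the Euler–Lagrange equation is $\operatorname{div}J(L)=m^2\phi$. With $\hat\phi(\xi)=\int e^{-i\xi\cdot x}\phi\,dx$, it reads
$$(\xi\cdot\xi+m^2)\hat\phi(\xi)=P(\xi):=i\sum_j\xi_j\hat S_j(\xi). \tag{15}$$
Let
$$\mathcal T_\lambda=\{\xi\in\mathbb C^3:|\operatorname{Im}\xi|<\lambda\},\qquad \mathcal Q_\lambda=\{\xi\in\mathcal T_\lambda:\xi\cdot\xi+m^2=0\}.$$
The set $\mathcal Q_\lambda$ is described by $\operatorname{Re}\xi\perp\operatorname{Im}\xi$ and $|\operatorname{Im}\xi|^2=m^2+|\operatorname{Re}\xi|^2<\lambda^2$. For $m<\lambda\le\infty$ it is a disc bundle over $S^2$, and thus a connected smooth complex hypersurface.

The next lemma is a nonlinear version of the division argument behind Rellich-type theorems (cf. [8]).

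**Lemma 8.** *We have $\int e^{\lambda|x|}\rho_u<\infty$ for all $\lambda<2m$, so $P$ is holomorphic on $\mathcal T_{2m}$. If $P=0$ on $\mathcal Q_{2m}$, then $u$ is compactly supported.*

*Proof.* Put
$$M(\lambda)=\sup_{|y|\le\lambda}\int e^{y\cdot x}\rho_u\,dx,\qquad\lambda_*=\sup\{\lambda\geq 0:M(\lambda)<\infty\}.$$
By convexity, it suffices to take $|y|=\lambda$ in the first supremum. A finite net of directions shows that $\int e^{\lambda|x|}\rho_u<\infty$ for $\lambda<\lambda_*$. So $P$ is holomorphic on $\mathcal T_{\lambda_*}$, with $|P(\xi)|\le C|\xi|M(|\operatorname{Im}\xi|)$. Estimates (16)–(19) below hold, with the same constants, for every direction of the $x_1$-axis.

*Step 1: a Caccioppoli inequality.* In the setting of Lemma 7, replace $u$ on $x_1>s$ by three successive pieces: the map $H$, then $q((1-y/\delta)f)$ for $0\le y\le\delta$, then the constant $1$. By (5), the new part has energy at most $C\delta\mu(s)+C\delta^{-1}\|\phi(s,\cdot)\|_2^2$.

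Since $m^2\|\phi(s,\cdot)\|_2^2\le\mu(s)\le\delta^3$, this energy is $O(\delta^2)$. So there is a constant $\delta_1>0$ such that the degree is unchanged for $\delta\le\delta_1$. Minimality gives
$$\varepsilon(s)\le C\delta\mu(s)+C\delta^{-1}\|\phi(s,\cdot)\|_2^2\qquad\text{if }\mu(s)+\varepsilon(s)\le\delta^3\le\delta_1^3. \tag{16}$$

For large good $s$, either (16) applies with $\delta=\delta_1$, or $\mu(s)\ge\delta_1^3/2\ge\varepsilon(s)$. In both cases $\varepsilon(s)\le-C\varepsilon'(s)$. Applying this in the six coordinate directions gives $\lambda_*>0$.

Next let $s\in\mathbb R$, $0<\tau\le1$ and $\delta=\theta\tau$, with $\theta\le\delta_1$. Let $\phi_\delta$ be the standard mollification of $\phi$ at scale $\delta$. Then
$$\int_{x_1>s-\tau}|\phi-\phi_\delta|^2\le\delta^2\varepsilon(s-2\tau).$$
Choose a good $s'\in(s-\tau,s)$ at which $\mu$ and $\|\phi(s',\cdot)\|_2^2$ are at most three times their averages over this interval.

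If $4\varepsilon(s-2\tau)\le\theta^3\tau^4$, then (16) applies at $s'$ and gives
$$\varepsilon(s)\le C_1\theta\,\varepsilon(s-2\tau)+C\theta^{-1}\tau^{-2}\int_{x_1>s-\tau}|\phi_\delta|^2 .$$
Otherwise $\varepsilon(s)\le4\theta^{-3}\tau^{-4}\varepsilon(s-2\tau)^2$. Fix $\theta$ with $C_1\theta\le\frac12e^{-4}$. In all cases,
$$\varepsilon(s)\le\tfrac12e^{-4}\varepsilon(s-2\tau)+C\tau^{-4}\Big(\varepsilon(s-2\tau)^2+\int_{x_1>s-\tau}|\phi_\delta|^2\Big). \tag{17}$$

*Step 2: doubling the decay rate.* Let $0<\lambda<\lambda_*$. Suppose that $\hat\phi$ extends holomorphically to a tube $\mathcal T_{\lambda'}$ with $\lambda'>\lambda$, and that
$$|\hat\phi(\xi)|\le N(1+|\xi|)\qquad\text{for }|\operatorname{Im}\xi|\le\lambda. \tag{18}$$
Take $\tau=1/(1+\lambda)$. Shifting the contour and using Plancherel's theorem gives $\|e^{\lambda x_1}\phi_\delta\|_2^2\le C(1+\lambda)^5N^2$. Also $\varepsilon(s)\le M(\lambda)e^{-\lambda s}$. So by (17), the function $Y(s)=e^{2\lambda s}\varepsilon(s)$ satisfies
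$$Y(s)\le\tfrac12Y(s-2\tau)+C(1+\lambda)^9(M(\lambda)+N)^2 .$$
Since $Y(s)\to0$ as $s\to-\infty$, iteration gives
$$\varepsilon(s)\le C(1+\lambda)^9(M(\lambda)+N)^2e^{-2\lambda s}. \tag{19}$$
In particular $\lambda_*\ge2\lambda$.

By (15), the hypothesis (18) holds whenever $\lambda<\min(\lambda_*,m)$. Thus $\lambda_*\ge2\min(\lambda_*,m)$, which forces $\lambda_*\ge2m$.

*Step 3: compact support.* Suppose $P=0$ on $\mathcal Q_{2m}$. By connectedness, $P=0$ on $\mathcal Q_{\lambda_*}$. So $\hat\phi=P/(\xi\cdot\xi+m^2)$ is holomorphic on $\mathcal T_{\lambda_*}$.

The denominator is a monic quadratic polynomial in $\xi_1$. If $|\operatorname{Im}\xi|+r<\lambda_*$, Jensen's formula therefore gives, for each component,
$$r^2|\hat\phi(\xi)|\le\max_{|w|=r}|P(\xi+we_1)|.$$
So (18) holds for every $\lambda<\lambda_*$, with $N=Cr^{-2}M(\lambda+r)$ whenever $0<r\le1$ and $\lambda+r<\lambda_*$. Step 2 now forces $\lambda_*=\infty$.

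Take $r=1$ and $\lambda\ge1$. Integrating (19) and using $M\ge E(u)\ge1$, we get
$$M(2\lambda-1)\le C(1+\lambda)^{10}M(\lambda+1)^2 .$$
For $\nu_j=2^j+3$ this gives $\log M(\nu_{j+1})\le2\log M(\nu_j)+C(j+1)$. Hence $M(\nu_j)\le e^{R_0\nu_j}$ for some $R_0$ and all $j$. It follows that $\varepsilon(s)=0$ for $s>R_0$, in every direction. ∎

**Proof of Theorem 3(b).** Suppose $I_{k+l}=I_k+I_l$. Put $\phi'=\operatorname{Im}v$ and $S'=J(R)-\nabla\phi'$, and define $P'$ from $S'$ as in (15). Up to a common sign, these are the quantities $\phi,S,P$ of the minimiser $\bar v$. So (14), (15) and Lemma 8 apply to them.

We have
$$F(L+R)-F(L)-F(R)=2\big(J(L)\cdot R+L\cdot J(R)-L\cdot R\big)+O(|L|^2|R|^2).$$
With (2) and (14), this gives
$$\rho_{uv}-\rho_u-\rho_v=2S\cdot\nabla\phi'+2\big[\nabla\phi\cdot(\nabla\phi'+S')+m^2\phi\cdot\phi'\big]+O(\rho_u\rho_v).$$
Apply this identity with $v$ replaced by the minimiser
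$$v_{a,G}=(\operatorname{Re}v+G\operatorname{Im}v)(\cdot-a),\qquad a\in\mathbb R^3,\ G\in SO(3).$$
For almost every $a$, the square bracket integrates to zero for all $G$, by the Euler–Lagrange equation of $v$. Indeed, approximate $\phi$ in $H^1$ by test functions. Since $S'\in L^1$, the term containing $S'$ converges in $L^2(da)$ by Young's inequality, and the other terms converge for every $a$.

Hence, for almost every $a$ and all $G$, Lemma 4 gives
$$0\le E(u\,v_{a,G})-I_{k+l}\le2\langle G,K(a)\rangle+CW(a),$$
where
$$K(a)=\sum_j\int S_j(x)\otimes\partial_j\phi'(x-a)\,dx,\qquad W(a)=\int\rho_u(x)\rho_v(x-a)\,dx .$$
The group $SO(3)$ spans the $3\times3$ matrices and has Haar mean zero. Thus $\min_G\langle G,K\rangle\le-c_0|K|$ for an absolute constant $c_0>0$. We conclude that $|K|\le CW$.

By Lemma 8, $\int e^{\lambda|a|}W(a)\,da<\infty$ for $\lambda<2m$. So $\hat K$ is holomorphic on $\mathcal T_{2m}$. By (15),
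$$(\xi\cdot\xi+m^2)\hat K(\xi)=-P(\xi)\otimes P'(-\xi)$$
for real $\xi$, and therefore on all of $\mathcal T_{2m}$. The right side thus vanishes on the connected complex manifold $\mathcal Q_{2m}$, so $P$ or $P'$ vanishes identically there. By Lemma 8, $u$ or $v$ is compactly supported, a contradiction. ∎

## 6. Proofs of Theorems 1 and 2

Two compactly supported minimisers can be translated to have disjoint supports. This gives the following fact.

(∗) If $I_k$ and $I_l$ have compactly supported minimisers and $I_{k+l}=I_k+I_l$, then $I_{k+l}$ is attained.

Combining (∗) with Theorem 3(a), we get
$$k\in\mathcal A\ \text{ and }\ I_{2k}=2I_k\quad\Longrightarrow\quad2k\in\mathcal A. \tag{20}$$

**Proof of Theorem 1.** Lemma 6 with $B=1$ gives $|B_j|=1$, so $\pm1\in\mathcal A$.

Given $N\ge1$, let $k$ be the largest minimiser of $I_k/k$ over $\mathcal A\cap[1,N]$. There are two cases.

* If $I_{2k}=2I_k$, then $2k\in\mathcal A$ by (20), with the same energy per unit degree as $k$. Maximality of $k$ gives $N<2k\le2N$.
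* If $I_{2k}<2I_k$, take an optimal decomposition of $2k$. Since $\sum|B_j|\ge2k$, some piece has $I_{B_j}/|B_j|<I_k/k$. Hence $|B_j|>N$, while $|B_j|<3k\le3N$ by Lemma 6.

This proves part 2. The case $N=1$ gives $2\in\mathcal A$, which completes part 1.

For part 3, take an optimal decomposition of $B$ with the fewest pieces. Subadditivity forces
$$I_{B_i+B_j}=I_{B_i}+I_{B_j}\qquad(i\ne j). \tag{21}$$
This excludes $B_i=-B_j$, because $I_0=0$. If $B_i=B_j$, then (20) merges the two pieces and gives a shorter optimal decomposition, which is impossible. ∎

**Proof of Theorem 2.** Use the same shortest decomposition, and choose a minimiser for each piece. By (21) and Theorem 3(b), at most one of these minimisers is not compactly supported. By (21) and (∗), at most one is compactly supported. So either there is a single piece, or there are two and one of them is compactly supported.

Let $n=\#(\mathcal A\cap[1,\frac32N))$. By Lemma 6, every $B\in[1,N]$ has the form $a$, or $a\pm a'$ with $a>a'$, where $a,a'$ belong to this set. Therefore $N\le n+2\binom n2=n^2$. ∎
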